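\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\swapnumbers
\newtheorem{lma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathsf R}
\newcommand{\Sph}{\mathsf S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Quasispheres and Jacobians Modulo Lipschitz Maps]{Quasispheres and Quasiconformal Jacobians Modulo Lipschitz Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every planar quasidisk can be mapped onto the disk by a Lipschitz quasiconformal map. We show that this fails in every higher dimension, even for quasiballs with dilatation arbitrarily close to one. Consequently, the dyadic construction that produces all quasicircles up to bi-Lipschitz equivalence does not produce all quasispheres. We also construct a planar quasiconformal map $f$ such that no quasiconformal Jacobian dominates $1+J_f$. Thus a sum of two quasiconformal Jacobians need not be comparable to a quasiconformal Jacobian, and the graph of a quasiconformal map need not be a bi-Lipschitz plane.
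\end{abstract}
\maketitle

\section{Introduction}

A \emph{$K$-quasiball} in $\R^n$ is the image of the unit ball under a $K$-quasiconformal self-homeomorphism of $\R^n$, and its boundary is a \emph{quasisphere}. When $n=2$ these sets are completely known up to bi-Lipschitz equivalence. Rohde \cite{Ro} gave a catalog of planar quasicircles, and Herron and Meyer \cite{HM} gave one of metric quasicircles. This paper asks how much of that theory survives for surfaces. We show that two of its basic features do not.

The first feature is that every quasicircle arises by \emph{expanding} a round circle. Rohde's proof starts from a measure \cite[Theorem~1.2]{Ro} that provides a Lipschitz quasisymmetric map of the quasicircle onto $\Sph^1$. Bishop \cite{Bi1} proved the following version for domains.
\begin{quote}\em
Every simply connected proper subdomain of the plane, with its inner metric, can be mapped onto the disk by a Lipschitz quasiconformal map.
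\end{quote}

The construction of Herron and Meyer makes sense in every dimension. Let $S=\partial[0,1]^n$. Assign a number $\Delta(Q)$ to each dyadic $(n-1)$-cube $Q\subset S$ so that $\Delta=1$ on the faces,
\[
 \tfrac12\Delta(Q)\le\Delta(Q')\le\Delta(Q)\quad\text{for each child $Q'$ of $Q$},
\]
and $\Delta(Q)\to0$ uniformly as the generation of $Q$ increases. Let $d_\Delta(p,q)$ be the infimum of $\sum\Delta(Q_i)$ over all chains of dyadic cubes joining $p$ to $q$. We call $(S,d_\Delta)$ a \emph{dyadic model sphere}. For $n=2$ these models include a bi-Lipschitz copy of every metric quasicircle \cite{HM}.

The second feature is \emph{additivity}. A sum of two increasing quasisymmetric maps of the line is quasisymmetric, so the sum of the two metrics they induce is again the metric of a line. For surfaces, the corresponding question belongs to the \emph{quasiconformal Jacobian problem} of David and Semmes \cite{DS}: which weights are comparable to the Jacobian of a quasiconformal map? In the plane, that problem is equivalent to recognizing $\R^2$ up to bi-Lipschitz equivalence; see \cite{BHS}. The standard necessary condition, strong $A_\infty$, is preserved by sums.

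Our main result is the following.

\begin{thm*}
Let $K_0>1$ and $n\ge3$.
\begin{itemize}
\item[(A)] There is a $K_0$-quasiball $\Omega\subset\R^n$ such that no quasisymmetric homeomorphism $\partial\Omega\to\Sph^{n-1}$ is Lipschitz. No quasiconformal map of $\Omega$ onto the unit ball has bounded derivative.
\item[(B)] The quasisphere $\partial\Omega$ is not bi-Lipschitz equivalent to any dyadic model sphere.
\item[(C)] There is a $K_0$-quasiconformal map $f$ of $\R^2$, equal to the identity outside the unit disk, such that no quasiconformal map $h$ of $\R^2$ satisfies
\[
 J_h\ge 1+J_f\quad\text{almost everywhere}.
\]
In particular, $1+J_f$ is not comparable to a quasiconformal Jacobian. The graph of $f$ in $\R^4$ is not bi-Lipschitz equivalent to $\R^2$, and $f$ is not of the form $g_1\circ g_2^{-1}$ with $g_1,g_2$ Lipschitz and quasiconformal.
\end{itemize}
\end{thm*}

By (A), the plane is the only dimension in which Bishop's theorem holds for all quasiballs. By (C), no condition that is preserved by sums can characterize planar quasiconformal Jacobians up to comparability. These results are obstructions. We do not solve the Jacobian problem, and (B) excludes the direct generalization of \cite{HM} but not every conceivable catalog. Our proof of (C) works only in the plane.

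The closest earlier examples are these. Laakso \cite{La} constructed a strong $A_\infty$ deformation of the plane that has no bi-Lipschitz embedding in any Euclidean space; it therefore says nothing about quasispheres in $\R^3$. Bishop \cite{Bi2} found an $A_1$ weight that is not comparable to a quasiconformal Jacobian, and a corresponding surface in $\R^3$ that is not a bi-Lipschitz plane. Huang and Bian \cite{HB} adapted his method to chord-arc hypersurfaces with small constant. Those surfaces are built by expanding a plane, so they do have Lipschitz quasisymmetric maps onto it, and (A) needs a different obstruction. Kovalev \cite{Ko} constructed a compact null set on which no quasiconformal Jacobian blows up. In \cite{Bi2} and \cite{Ko} the growth of the weight is prescribed freely, whereas in (C) it must come from a single quasiconformal map. For positive results, see \cite{Me} on quasiballs and \cite{BHS,KM} on Jacobians.

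There are two new ideas. The first is a foliation of a box in a hyperplane that a $(1+\eps)$-bi-Lipschitz map of $\R^n$ can nearly straighten, but that no $K$-quasiconformal map of the hyperplane can. We straighten it with Kuiper's corrugations \cite{Ku}. We then amplify the discrepancy by repetition at smaller scales, as in Burago and Kleiner \cite{BK} and Laakso \cite{La}. The second idea is a small perturbation of the identity, conformal outside tiny disks, that lengthens every curve avoiding the disks when length is measured with a suitable convex function of $\log|f'|$. We compare this gain with the cost of Bishop's detours \cite{Bi2}. Kovalev's device \cite{Ko} of crossing the disks that have large images lets us treat all dilatations.

Section~\ref{S:prelim} collects background and three elementary lemmas. Section~\ref{S:fol} treats the foliation and Section~\ref{S:dip} the perturbation; these two sections are independent and have separate notation. The Theorem is proved in Section~\ref{S:proof}.

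\section{Preliminaries}\label{S:prelim}

\subsection{Basic Information}
We write $|E|$ for the volume of $E$. Quasiconformal maps may reverse orientation, and $J_f=|\det Df|$. A homeomorphism $f$ is \emph{$\eta$-quasisymmetric} if $|p-q|\le t|p-q'|$ implies $|f(p)-f(q)|\le\eta(t)|f(p)-f(q')|$, where $\eta$ is a homeomorphism of $[0,\infty)$.

We use the following standard facts, valid for $k\ge2$; see \cite{Va,He}. A $K$-quasiconformal map $f$ of $\R^k$ and its inverse are $\eta$-quasisymmetric, with $\eta$ depending only on $K$ and $k$, and $|f(E)|=\int_EJ_f$. Self-homeomorphisms of $\R^k$ or $\Sph^k$ are quasiconformal if and only if they are quasisymmetric. A quasiconformal self-map of a ball extends by reflection. The $K$-quasiconformal maps that equal the identity outside a fixed ball form a compact family. Finally, quasiballs are uniform domains \cite{MS}, hence quasiconvex.

\subsection{Dyadic Cubes}
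The next lemma is a version of a standard criterion.

\begin{lma}\label{L:dyadic}
Let $n\ge3$ and let $u\colon\partial[0,1]^n\to\Sph^{n-1}$ be a homeomorphism. If $(\diam u(Q))^{n-1}\le C|u(\operatorname{int}Q)|$ for all dyadic cubes $Q$, then $u$ is quasisymmetric.
\end{lma}

\begin{proof}
Let $u_k$ be the multilinear interpolation of $u$ on the cubes of generation $k$. On such a cube $Q'$ we have $\|Du_k\|\le C2^k\diam u(Q')$. Hence $\int_Q\|Du_k\|^{n-1}\le C|u(Q)|$ for each cube $Q$ of an earlier generation. Since $u_k\to u$ uniformly, $u$ belongs to $W^{1,n-1}$ and satisfies the same inequality. Such a homeomorphism is differentiable almost everywhere, and shrinking $Q$ gives $\|Du\|^{n-1}\le CJ_u$. Thus $u$ is quasiconformal, and so quasisymmetric.
\end{proof}

\subsection{Detours}
This lemma is due to Bishop \cite{Bi2,Bi3}; see also \cite[Lemma~5.1]{Ko}.

\begin{lma}\label{L:detour}
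Let $B(p_j,1)$ be disjoint disks in the plane, let $0<q\le1/100$, and let $[w,w']$ be a segment of length $\ell\ge2$. There is a polygonal path of length at most $(1+Cq^3)\ell$ that misses all the disks $\overline B(p_j,q)$. It lies in the open $1$-neighborhood of $[w,w']$ and joins $B(w,1)$ to $B(w',1)$.
\end{lma}

\begin{proof}
At most $C\ell$ centers lie within distance $1$ of the segment. Averaging over perpendicular translations by at most $1/4$, we find a translate that meets at most $Cq\ell$ of the small disks. If one of these has its center within $1/2$ of an endpoint, shorten the segment by at most $1/2+2q$ to miss it. For each of the others, replace the subsegment of length $1/2$ centered at the point nearest to $p_j$ by a tent of height $3q$. The tent lies in $B(p_j,1)\setminus\overline B(p_j,q)$ and adds at most $36q^2$ to the length.
\end{proof}

\subsection{Dense Forests}
We need a separated set that comes close to every long segment. Sets of this kind also appear in \cite{Bi3}. For small $\delta>0$ put
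\begin{equation}\label{E:bV}
 b=\delta^{2/3},\qquad\Lambda=\log(1/\delta),\qquad V=\Lambda^2/b.
\end{equation}

\begin{lma}\label{L:forest}
For small $\delta$ there is a $1$-separated set $Z\subset\R^2$, invariant under the square lattice of side $10V$, such that every segment of length $V/2$ passes within distance $b$ of $Z$.
\end{lma}

\begin{proof}
Take a Poisson process of intensity one on the torus of side $10V$, and keep the points at distance greater than $1$ from all the others. For a unit segment, consider the event that its $2$-neighborhood contains exactly one Poisson point and that this point is within $b/2$ of the segment. This event has probability at least $cb$, and when it occurs the point is kept.

A segment of length between $V/3$ and $V$ contains at least $V/30$ unit segments with disjoint $2$-neighborhoods. So its $b/2$-neighborhood contains no kept point with probability at most $\exp(-c\Lambda^2/30)$. There is a family of at most $(CV/b)^4$ such segments that approximates every segment of length $V/2$ within $b/2$. For small $\delta$, a union bound finishes the proof.
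\end{proof}

\section{Foliated Boxes and Corrugations}\label{S:fol}

Fix $n\ge3$. Write points of $\R^n$ as $(x,s,z)\in\R\times\R^{n-2}\times\R$, and identify $\R^{n-1}$ with $\{z=0\}$. Let $e$ and $e'$ be the unit vectors in the $x$ and $s_1$ directions. In this section $C$ denotes constants that depend only on $n$.

\subsection{The Foliation}
Fix a small rational $\theta>0$. Put
\begin{gather*}
 Q=[0,1]\times[0,M]^{n-3},\\
 B^-=[\mu,\tfrac12-\mu]\times[1,M-1]^{n-3},\qquad B^+=B^-+\tfrac12e',
\end{gather*}
where the rational $\mu>0$ is so small, and the integer $M$ so large, that
\[
 \lambda:=(1+\theta)\frac{|B^-|+|B^+|}{|Q|}>1.
\]
Choose $\beta\in C_c^\infty(\operatorname{int}Q)$ with $|\beta|+|\nabla\beta|\le C$, with $\nabla\beta=e'$ on $B^-$, and with $\nabla\beta=-e'$ on $B^+$.

Given $A\ge100$, let $P=[0,A]\times Q$, $T^-=[A/8,3A/8]$ and $T^+=[5A/8,7A/8]$. Choose $\alpha\in C_c^\infty(0,A)$ with $|\alpha|,|\alpha'|\le1$, with $\alpha=1$ on $T^-$, and with $\alpha=-1$ on $T^+$. Define
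\[
 L_0(x,s)=(x,\ s+\theta\alpha(x)\beta(s)e').
\]
This is a $2$-bi-Lipschitz diffeomorphism supported in the interior of $P$. It stretches each of $T^\pm\times B^\pm$ by the factor $1+\theta$ in the direction $e'$, onto a box $R^\pm$. Therefore
\begin{equation}\label{E:vol}
 |R^-|+|R^+|=\lambda|P|/4.
\end{equation}

Call $\rho>0$ \emph{admissible} if $R^-$ and $R^+$ are tiled by translates of $\rho P$. There are arbitrarily small admissible numbers. Fix one, and call the tiles the \emph{children} of $P$. If a map $U$ is supported in $P$, or in $P\times[-1,1]$, let $U^\#$ be the map that acts as a homothetic copy of $U$ at each child and as the identity elsewhere. Define
\[
 L_{i+1}=L_i^\#\circ L_0.
\]

Given integers $j$ and $m$, put $\ell=mA$. The \emph{plates} of generation $0$ are the $m$ translates of $P$ that tile $[0,\ell]\times Q$. The plates of generation $i+1$ are the children of those of generation $i$. Let $L$ act as $L_j$ on each plate of generation $0$. The \emph{leaves} are the disjoint smooth arcs
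\[
 c(x)=L(x,s),\qquad 0\le x\le\ell,
\]
one for each $s\in Q$.

The curves $x\mapsto L_0(x,s)$ are parallel to $e$ inside $R^\pm$, and each $L_i$ is the identity near $\partial P$. Induction now gives the following, for $0\le i\le j$.
\begin{itemize}
\item[(L1)] Each leaf is a graph over the $x$-axis, and $|c'-e|\le1$.
\item[(L2)] Rescale a plate of generation $i$ to be $P$. The leaves cross it along the curves $x\mapsto L_{j-i}(x,s)$, and $|L_{j-i}-L_0|\le\rho\diam Q$.
\item[(L3)] The plates of generation $i$ are partitioned into \emph{rows}. The plates in a row are crossed by the same leaves, in the same relative positions. Their $x$-intervals do not overlap and have total length $4^{-i}\ell$.
\end{itemize}

Put $p_-=-Ae$ and $p_+=(\ell+A)e$. If $\ell/\delta$ is an integer, the \emph{$\delta$-chords} of a leaf $c$ are the segments $[c(k\delta),c((k+1)\delta)]$.

\subsection{Straightening in the Hyperplane}

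\begin{prop}\label{P:rigid}
Given $\theta$ and $K$, there are $A,j,m$, $\tau\in(0,1)$ and $\rho_0>0$ with the following property. For each admissible $\rho\le\rho_0$ there is a finite set of \emph{marked} leaves such that, for all sufficiently small $\delta$ and all $K$-quasiconformal maps $\Phi$ of $\R^{n-1}$, some $\delta$-chord $[p,p']$ of a marked leaf satisfies
\begin{equation}\label{E:gain}
 \frac{|\Phi(p)-\Phi(p')|}{\delta}>(1+\tau)\frac{|\Phi(p_+)-\Phi(p_-)|}{|p_+-p_-|}.
\end{equation}
\end{prop}

\begin{proof}
Let $0<\kappa\le1/2$, to be chosen, and let $S_0$ be a finite $\kappa$-dense subset of $Q$. The \emph{test leaves} of a plate are those that correspond in (L2) to the points $s\in S_0$. We mark the test leaves of all plates of generation at most $j$.

We may assume that $\Phi$ fixes $p_-$ and $p_+$. For a plate $P'$ put $X(P')=|\Phi(P')|/|P'|$. Call a plate of generation $i$ \emph{flat} if each of its test leaves satisfies
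\begin{equation}\label{E:flat}
 |\Phi(c(x))-\Phi(c(x'))-(x-x')e|\le\kappa\rho^i
\end{equation}
for all $x,x'$ in the $x$-interval of the plate.

\smallskip\noindent\emph{Step 1: $X$ is bounded above and below on flat plates.}
Conjugate $\Phi$ by a homothety so that a given flat plate becomes $P$. On a test leaf, points whose $x$-coordinates differ by $1$ are at distance between $1$ and $2$, and their images are at distance between $1/2$ and $2$. Every point of $P$ is within $\diam Q$ of that leaf. So quasisymmetry gives a homeomorphism $\omega$ of $[0,\infty)$, depending only on $n,\theta,K$, such that
\begin{equation}\label{E:omega}
 |\Phi(p)-\Phi(p')|\le\omega(|p-p'|),\qquad|p-p'|\le\omega(|\Phi(p)-\Phi(p')|)
\end{equation}
for $p\in P$ and $p'\in\R^{n-1}$. Thus $\Phi(P)$ lies within bounded distance of a segment of length $A$, and it contains at least $A/2$ disjoint balls of a fixed radius. Hence
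\begin{equation}\label{E:X}
 C_1^{-1}\le X(P)\le C_1,\qquad C_1=C_1(n,\theta,K).
\end{equation}
Fix $j$ with $\lambda^{j/3}>C_1^2$.

\smallskip\noindent\emph{Step 2: $X$ decreases from a flat plate to its children.}
Keep the normalization of Step 1, and let $\rho_0=\kappa/\diam Q$. Let $P^-$ and $P^+$ be the parts of $P$ where $s_1<1/2$ and $s_1>1/2$. By (L2), each curve $L_0(\cdot,s)$ stays within $3\kappa$ of a test leaf.

Suppose $(x,s)\in T^\pm\times B^\pm$ and $x+t\in[1,A-1]$. By \eqref{E:flat} and \eqref{E:omega}, the point $\Phi(L_0(x,s))+te$ lies within $\kappa+2\omega(3\kappa)$ of $\Phi(L_0(x+t,s))$. It is therefore the image under $\Phi\circ L_0$ of a point within $2\omega(\kappa+2\omega(3\kappa))$ of $(x+t,s)$. Fix $\kappa$ so that this number is less than $\mu$. Then that point lies in $P^\pm$, and we conclude that
\[
 \Phi(R^\pm)+te\subset\Phi(L_0(P^\pm))
\]
for all $t$ in an interval $I$ of length $3A/4-2$.

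A line parallel to $e$ meets $\Phi(R^\pm)$ in a compact set $Y$ of diameter at most $A/4+C_2$, where $C_2=1+2\omega(\diam Q)$. If $Y$ is not empty, then $Y+Ie$ has length at least $|Y|+|I|$. By Fubini's theorem,
\[
 |\Phi(L_0(P^\pm))|\ge\Bigl(1+\frac{3A/4-2}{A/4+C_2}\Bigr)|\Phi(R^\pm)|.
\]
Fix $A$ so large that the factor on the right is at least $4\lambda^{-1/3}$. Add the two inequalities and use \eqref{E:vol}. This shows that the average of $X$ over the children of $P$ is at most $\lambda^{-2/3}X(P)$. Consequently, at least the fraction $\pi_0:=1-\lambda^{-1/3}$ of the children $P'$ satisfy
\begin{equation}\label{E:drop}
 X(P')\le\lambda^{-1/3}X(P).
\end{equation}

\smallskip\noindent\emph{Step 3: if \eqref{E:gain} fails for every chord, most plates are flat.}
Fix $\tau$ so small that
\[
 \pi_1:=7\tau\,4^j(2A/\kappa)^2\,\#S_0<\pi_0^j/(j+1).
\]
The endpoints of each leaf lie within $A+\diam Q$ of $p_-$ and $p_+$. By quasisymmetry, we can fix $m$ so large that their images lie within $\tau\ell$ of $p_-$ and $p_+$.

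Let $c$ be a marked leaf, and let $\gamma$ be the piecewise linear interpolation of $\Phi\circ c$ at the multiples of $\delta$. Since \eqref{E:gain} fails, $|\gamma'|\le1+\tau$. Hence
\[
 \int_0^\ell|\gamma'-e|^2\,dx\le(1+\tau)^2\ell-2(1-2\tau)\ell+\ell\le7\tau\ell.
\]
By (L1) and quasisymmetry, $|\Phi\circ c-\gamma|\le2(\eta(2)+1)\delta$. We take $\delta$ so small that this is at most $\kappa\rho^j/4$. Then a plate is flat provided that, for each of its test leaves, the mean of $|\gamma'-e|^2$ over its $x$-interval is at most $(\kappa/2A)^2$. Apply Chebyshev's inequality in each row, using (L3). In each generation $i\le j$, the fraction of plates that are not flat is at most $\pi_1$.

\smallskip\noindent\emph{Step 4: conclusion.}
Choose nested plates $P_0\supset\dots\supset P_j$ uniformly at random. Let $q_i$ be the probability that $P_0,\dots,P_i$ are all flat and that \eqref{E:drop} holds at each of the first $i$ steps. Then $q_0\ge1-\pi_1$ and $q_{i+1}\ge\pi_0q_i-\pi_1$. So $q_j\ge\pi_0^j-(j+1)\pi_1>0$. Thus there are flat plates with $X(P_j)\le\lambda^{-j/3}X(P_0)$. This contradicts \eqref{E:X} and the choice of $j$.
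\end{proof}

\subsection{Straightening in Space}

\begin{prop}\label{P:flex}
Given $\eps>0$, let $\theta$ be sufficiently small in terms of $\eps$ and $n$. Let $A,j,m,\tau$ be arbitrary. For every sufficiently small admissible $\rho$ and every finite set of marked leaves, there is a smooth $(1+\eps)$-bi-Lipschitz diffeomorphism $G$ of $\R^n$ such that:
\begin{enumerate}
\item[\rm(a)] $G$ is the identity outside the closed $2$-neighborhood $\Pi$ of $[0,\ell]\times Q\times\{0\}$;
\item[\rm(b)] $|(G\circ c)'-e|\le\tau/20$ for each marked leaf $c$;
\item[\rm(c)] $DG$ is a conformal matrix at each point of each marked leaf.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ near $0$, and extend $L_0$ to $\R^n$ by
\[
 \hat L(x,s,z)=(x,\ s+\theta\alpha(x)\beta(s)\chi(z)e',\ z).
\]
Let $J(q)$ be the mean of $\exp(iq\sin t)$ over a period. It is real and equals $1-q^2/4+O(q^4)$. Choose $0<q_0\le C\sqrt\theta$ with $J(q_0)=1/(1+\theta)$. For $0\le q\le q_0$ the function
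\[
 \Theta(q,t)=\int_0^t\Bigl(\frac{\exp(iq\sin u)}{J(q)}-1\Bigr)du
\]
is $2\pi$-periodic in $t$, and $|\Theta|+|\partial_t\Theta|\le Cq$.

Let $q(x,s)=q_0\tilde\alpha(x)\tilde\beta(s)$. Here $\tilde\alpha$ and $\tilde\beta$ are cutoff functions with values in $[0,1]$, supported in the interiors of $[0,A]$ and $Q$, and equal to $1$ on $T^\pm$ and $B^\pm$. For large $N$ let $\Psi$ be the map of $\R^n$ that changes only the complex coordinate $s_1+iz$, adding to it
\[
 \chi(Nz)\Bigl[N^{-1}\Theta(q,Ns_1)+iz\bigl(\exp(iq\sin Ns_1)-1\bigr)\Bigr],\qquad q=q(x,s).
\]
Since $N|z|\le1$ on the support of this term, we have
\[
 \|D\Psi-\mathrm{Id}\|\le Cq_0+O(1/N),\qquad|\partial_x\Psi-e|=O(1/N).
\]
On $T^\pm\times B^\pm\times\{0\}$, the matrix $D\Psi$ is the stretch by $1+\theta$ in the direction $e'$ followed by a rotation. On the same set, $D\hat L$ is that stretch.

For large $N$, the map $G_0=\Psi\circ\hat L^{-1}$ is therefore a $(1+C\sqrt\theta)$-bi-Lipschitz diffeomorphism supported in the interior of $P\times[-1,1]$. Moreover, $DG_0$ is orthogonal on $R^\pm$, and $\partial_xG_0=e$ wherever $x\in T^\pm$. Define
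\[
 G_{i+1}=G_0\circ G_i^\#.
\]
The map $G_i^\#$ preserves $(R^-\cup R^+)\times[-\rho,\rho]$ and is the identity elsewhere. On this set $DG_0$ is as close to orthogonal as we wish, if $\rho$ is small in terms of $N$. So for small $\rho$ the map $G_j$ is $(1+C\sqrt\theta)$-bi-Lipschitz, with $C$ independent of $j$.

Let $\xi_i=\sup|\partial_x(G_i\circ L_i)-e|$. As $G_0\circ L_0$ is the restriction of $\Psi$, we have $\xi_0=O(1/N)$. Next,
\[
 G_{i+1}\circ L_{i+1}=G_0\circ(G_i^\#\circ L_i^\#)\circ L_0.
\]
Where $L_0(x,s)$ lies outside the children, this is $G_0\circ L_0$. Where it lies in a child, $\partial_xL_0=e$ and $DG_0\,e=e$. Hence $\xi_{i+1}\le\max\{\xi_0,2\xi_i\}$. We choose $N$ so that $2^j\xi_0\le\tau/20$, and then take $\rho$ small. The map $G'$ that acts as $G_j$ at each plate of generation $0$ satisfies (a) and (b).

It remains to arrange (c). Along a marked leaf $c$, take a smooth orthonormal frame $u_1,\dots,u_n$ with $u_1$ tangent to $c$. Put $D=DG'(c(x))$, and let $v_1,\dots,v_n$ be obtained from $Du_1,\dots,Du_n$ by the Gram--Schmidt process. Define $B(x)$ by $Bu_k=|Du_1|D^{-1}v_k$. Then $DB$ is conformal, $Bu_1=u_1$, and $\|B-\mathrm{Id}\|\le C\sqrt\theta$. Also $B=\mathrm{Id}$ near the ends of the leaf.

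For small $t>0$ and points $p$ near $c$ with first coordinate $x$, put
\[
 H(p)=p+\chi(|p-c(x)|/t)\,(B(x)-\mathrm{Id})(p-c(x)).
\]
Do this near each marked leaf, and let $H$ be the identity elsewhere. Then $\|DH-\mathrm{Id}\|\le C\sqrt\theta+O(t)$. The map $H$ fixes the marked leaves pointwise, and $DH=B$ along them. So $G=G'\circ H$ has all the required properties.
\end{proof}

\section{Dipoles and Weighted Lengths}\label{S:dip}

In this section we use complex notation in the plane. Fix $0<\eps\le1/100$ and $R\ge8$. The number $\delta$ is small, $b,\Lambda,V$ are given by \eqref{E:bV}, and $Z$ is the set from Lemma~\ref{L:forest}. Write
\[
 Y=\{z:\dist(z,Z)\ge2\delta\}.
\]

\subsection{The Perturbation}
Let $z_1,\dots,z_N$ be the points of $Z$ in a fundamental square. Choose unimodular numbers $\sigma_j$ with $\sum\sigma_j=0$, and extend them periodically to $Z$. Let $\zeta$ be the Weierstrass zeta function of the period lattice. Outside the disks of radius $\delta$ about the points of $Z$, define
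\[
 v(z)=\eps\delta^2\sum_{j=1}^N\sigma_j\zeta(z-z_j).
\]
This function is periodic because $\sum\sigma_j=0$. In the disk about $z_*\in Z$, replace the singular term $\eps\sigma_*\delta^2/(z-z_*)$ by $\eps\sigma_*\overline{(z-z_*)}$. The resulting function $v$ is continuous.

If $u$ is a difference of two points of the fundamental square and $u_*$ is the lattice point nearest to $u$, then $\zeta(u)=(u-u_*)^{-1}+O(V^{-1})$ and $\zeta'(u)=-(u-u_*)^{-2}+O(V^{-2})$. Summing over the $1$-separated set $Z$ gives $|v|\le\delta+C\delta^2V\le C\delta$. Outside the disks it also gives
\begin{equation}\label{E:v}
 v'(z)=-\frac{\eps\sigma_*\delta^2}{(z-z_*)^2}+O(\eps\delta^2\Lambda),
\end{equation}
where $z_*$ is a point of $Z$ nearest to $z$. The same bound for the regular part holds inside the disks, so $v$ is $2\eps$-Lipschitz on the plane.

\subsection{All Curves Are Long}
If a rectifiable curve $\gamma\subset Y$ joins $z$ to $z'$, then
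\begin{equation}\label{E:linear}
 \int_\gamma ds\ge|z-z'|\quad\text{and}\quad\int_\gamma|1+v'|\,ds\ge|z-z'|-1.
\end{equation}
We get a definite gain for the weights
\[
 W_\vartheta=|1+v'|^\vartheta\exp\Bigl(\frac{(\log|1+v'|)^2}{4R}\Bigr),\qquad0\le\vartheta\le1.
\]

\begin{lma}\label{L:long}
If $\delta$ is small in terms of $\eps$ and $R$, then every rectifiable curve $\gamma\subset Y$ from $z$ to $z'$ satisfies
\[
 \int_\gamma W_\vartheta\,ds\ge(1+\delta^{14/5})(|z-z'|-2V).
\]
\end{lma}

\begin{proof}
We first construct an approximate primitive of $(1+v')^\vartheta$. The function $q=(1+v')^\vartheta-1-\vartheta v'$ is holomorphic outside the disks, and $|q|\le C|v'|^2$. Thus $|q|\le C\delta^4\Lambda^2$ at distance at least $1/4$ from $Z$.

On the annulus $\delta<|z-z_*|\le1/2$ write $q=g_*'+c_*/(z-z_*)$, where $g_*$ is holomorphic and vanishes at a point of the outer circle. Integrating over that circle shows that $|c_*|\le C\delta^4\Lambda^2$. It follows that $|g_*|\le C\delta$ on the annulus, and $|g_*|\le C\delta^4\Lambda^2$ where $|z-z_*|\ge1/4$. Let $\chi_*$ be a standard cutoff function that equals $1$ on $B(z_*,1/4)$ and is supported in $B(z_*,1/2)$. Put
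\[
 H(z)=z+\vartheta v(z)+\sum_{z_*\in Z}\chi_*(z)g_*(z).
\]
On $Y$ we have $|H(z)-z|\le b$, and $DH$ differs from multiplication by $(1+v')^\vartheta$ by at most $C\delta^3\Lambda^2$. So each subarc $\gamma'$ of $\gamma$ satisfies
\begin{equation}\label{E:split}
 \int_{\gamma'}W_\vartheta\,ds\ge(1-C\delta^3\Lambda^2)\len(H\circ\gamma')+\frac1{8R}\int_{\gamma'}(\log|1+v'|)^2ds.
\end{equation}

Rotate coordinates so that $z'-z$ is positive. Cut $\gamma$ at the first times when $\re H$ has increased by $V,2V,\dots$. This gives at least $|z-z'|/V-2$ subarcs, on each of which $\re H$ increases by $V$. Let $\gamma'$ be one of them. We claim that
\begin{equation}\label{E:either}
 \len(H\circ\gamma')\ge V+\frac{b^2}{4V}\qquad\text{or}\qquad\int_{\gamma'}(\log|1+v'|)^2ds\ge c\eps^2\delta^2.
\end{equation}

Suppose the first alternative fails, and let $p$ be the initial point of $H\circ\gamma'$. Then $H\circ\gamma'$ stays within $b$ of the horizontal line through $p$, and $\re H$ never falls more than $b$ below an earlier value. By Lemma~\ref{L:forest}, some $z_*\in Z$ lies within $b$ of the middle half of $[p,p+V]$.

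Consider the part of $\gamma'$ between the first times at which $\re H=\re z_*-10b$ and $\re H=\re z_*+10b$. It lies in $B(z_*,13b)$ and within $3b$ of the horizontal line through $z_*$. It starts at least $9b$ to the left of $z_*$ and ends at least $9b$ to the right. In polar coordinates $(r,\phi)$ about $z_*$, the angle therefore sweeps out an interval of length $\pi/2$. On two thirds of that interval, the real part of the main term in \eqref{E:v} has absolute value at least $\eps\delta^2/(2r^2)$. At those points $|\log|1+v'||\ge\eps\delta^2/(4r^2)$, because $\eps$ and $b^2\Lambda$ are small. Since $ds\ge r|d\phi|$ and $r\le13b$, the integral in \eqref{E:either} is at least $c\eps^2\delta^4/b^3=c\eps^2\delta^2$. This proves the claim.

Now $b^2/V=\delta^2/\Lambda^2$, while $\delta^3\Lambda^2V=\delta^{7/3}\Lambda^4$. So for small $\delta$, \eqref{E:split} and \eqref{E:either} give
\[
 \int_{\gamma'}W_\vartheta\,ds\ge V+\frac{\delta^2}{8\Lambda^2}=\Bigl(1+\frac{\delta^{8/3}}{8\Lambda^4}\Bigr)V\ge(1+\delta^{14/5})V.
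\]
Summing over the subarcs finishes the proof.
\end{proof}

\subsection{Some Curves Are Short}
An expanding quasiconformal map produces curves in $Y$ at a relative cost of only $\delta^3$, which is less than the gain in Lemma~\ref{L:long}. The distinction between small and large disks in the proof is taken from \cite{Ko}.

\begin{lma}\label{L:short}
For each $K$ there is $C_0\ge1$ such that the following holds for small $\delta$. Let $W\colon Y\to[1/2,2]$ be continuous, let $0<t<\delta$, and let $h$ be a $K$-quasiconformal map of the plane. Let $D=|z_0-z_1|\ge C_0$. Suppose that each $z\in B(z_0,C_0D)$ with $\dist(z,Z)\ge4\delta$ satisfies
\begin{align*}
 W(z')&\le(1+\delta^3)W(z)&&\text{for }|z'-z|\le t,\\
 |h(z')-h(z)|&\ge W(z)t&&\text{for }|z'-z|=t.
\end{align*}
Then some curve $\gamma\subset Y$ joins $B(z_0,1)$ to $B(z_1,1)$ and has
\[
 \int_\gamma W\,ds\le(1+C_0\delta^3)|h(z_0)-h(z_1)|+C_0.
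\]
\end{lma}

\begin{proof}
Let $g=h^{-1}$. For $z$ as in the hypothesis,
\begin{equation}\label{E:step}
 g\bigl(\overline B(h(z),W(z)t)\bigr)\subset\overline B(z,t).
\end{equation}
Let $|z-z_0|\le C_0D-1$. The disk $B(z,1/2)$ contains a disk $B'$ of radius $1/10$ at distance at least $4\delta$ from $Z$. Follow a shortest segment from the image of the center of $B'$ to $h(\partial B')$, in steps of length $t/2$. By \eqref{E:step}, the segment has length at least $1/30$. Quasisymmetry then gives $c_0=c_0(K)>0$ with
\begin{equation}\label{E:c0}
 h(B(z,1/2))\supset B(h(z),2c_0).
\end{equation}

Call $z_*\in Z\cap B(z_0,C_0D-1)$ \emph{small} if $h(\overline B(z_*,4\delta))\subset\overline B(h(z_*),A\delta)$, where $A=40\eta(2)$. By \eqref{E:c0}, the disks $B(h(z_*),c_0)$ are disjoint and $|h(z_0)-h(z_1)|\ge2c_0$. Apply Lemma~\ref{L:detour}, scaled by $c_0$, to $[h(z_0),h(z_1)]$. We get a path $\Gamma$ with
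\[
 \len\Gamma\le(1+C(K)\delta^3)|h(z_0)-h(z_1)|
\]
such that $g(\Gamma)$ misses $\overline B(z_*,4\delta)$ for each small $z_*$. The path $g(\Gamma)$ joins $B(z_0,1/2)$ to $B(z_1,1/2)$ and lies in $\overline B(z_0,\eta(2)D)$. We take $C_0\ge\eta(2)+3$.

Travel along $\Gamma$, making stops according to the following rule. Let $w$ be the current stop and $z=g(w)$, and let $z'$ be the image under $g$ of the next stop.
\begin{itemize}
\item If $\dist(z,Z)\ge4\delta$, advance by the length $W(z)t$. By \eqref{E:step}, the segment $[z,z']$ lies in $Y$ and has $W$-length at most $(1+\delta^3)W(z)t$.
\item If $z\in B(z_*,4\delta)$, advance by the length $A\delta$. Since $z_*$ is not small, quasisymmetry of $g$ gives $|z'-z_*|\le4\eta(2)\delta$.
\end{itemize}
Whenever the image of a stop lies in a disk $B(z_*,2\delta)$, move it to a point on the boundary of that disk. This does not affect steps of the first kind. For a step of the second kind, join the two resulting points within the annulus $2\delta\le|z-z_*|\le4\eta(2)\delta$ by a curve of $W$-length at most $A\delta$.

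The last step may be incomplete, and it contributes at most $1$. Together these curves form a curve $\gamma$ with $\int_\gamma W\,ds\le(1+\delta^3)\len\Gamma+1$.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{P:block}
Given $K_0>1$, $K$ and $M$, there is a $K_0$-quasiconformal map $f$ of the plane, equal to the identity outside the unit disk $\mathsf D$, with the following property. If $h$ is a $K$-quasiconformal map of the plane and
\begin{equation}\label{E:dom}
 |h(z)-h(z')|\ge|z-z'|+|f(z)-f(z')|
\end{equation}
for all $z,z'\in\mathsf D$, then $\diam h(\mathsf D)\ge M$.
\end{prop}

\begin{proof}
Take $\eps$ with $(1+3\eps)/(1-3\eps)\le K_0$. Let $C_0$ be as in Lemma~\ref{L:short} and put $r_0=1/(4C_0)$. Choose $R\ge8$ with $r_0e^{R/4-1}\ge4M$. Then take $\delta$ small in terms of $\eps,K,R$.

\smallskip\noindent\emph{The weights.}
For $a\le R/4-1$ let $\psi_a(x)$ be the largest of the terms
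\[
 0,\qquad x,\qquad\frac x2+\frac{x^2}{4R}+a,
\]
where the third is included only when $|x|\le R$. The third term minus $\max\{0,x\}$ equals $a-R/4+(R-|x|)^2/(4R)$. So it can attain the maximum only when $|x|\le R-1$, and $\psi_a$ is continuous. Also $\psi_a(x)=\max\{0,x\}$ if $a\le0$. Put
\[
 a_i=R/4-1-i\log(1+\delta^{14/5}),
\]
and let $k$ be the first index with $a_k\le0$. Then $k\le R\delta^{-14/5}$.

\smallskip\noindent\emph{The maps.}
For $0\le i\le k$ we construct a $K_0$-quasiconformal map $f_i$, an open set $U_i\subset\mathsf D$ on which $f_i$ is conformal, a nonempty compact set $E_i\subset U_i$, and a radius $r_i$. For each $z\in E_i$ we require:
\begin{itemize}
\item $\overline B(z,3C_0r_i)\subset U_i$, and $\log|f_i'|$ varies by at most $\delta^3$ on this disk;
\item $|f_i(z')-f_i(z)|\ge|f_i'(z)|r_i/2$ when $|z'-z|=r_i$.
\end{itemize}
Start with $f_0=\mathrm{id}$, $U_0=\mathsf D$ and $E_0=\{0\}$.

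Given stage $i$, take a smooth function $0\le\chi\le1$ that equals $1$ on the open $2C_0r_i$-neighborhood $O$ of $E_i$ and is supported in the $3C_0r_i$-neighborhood. For small $r>0$ put
\[
 \varphi(z)=z+\chi(z)\,r\,v(z/r),\qquad f_{i+1}=f_i\circ\varphi.
\]
Choose $r$ so that $\|D\varphi-\mathrm{Id}\|\le3\eps$, $|\varphi(z)-z|\le r_i$, and
\begin{equation}\label{E:D}
 D:=r_i/r\ge(3V+C_0)/\delta^3.
\end{equation}
Then $\varphi$ is a $K_0$-quasiconformal map supported in $U_i$, where $f_i$ is conformal. So $f_{i+1}$ is $K_0$-quasiconformal. It is conformal on $U_{i+1}=\{z\in O:\dist(z,rZ)>\delta r\}$. Let
\[
 E_{i+1}=\{z:\dist(z,E_i)\le C_0r_i,\ \dist(z,rZ)\ge4\delta r\},
\]
and take $r_{i+1}\le\delta^5r$ small enough for the two requirements. Finally put $f=f_k$.

\smallskip\noindent\emph{The estimate.}
Let $h$ satisfy \eqref{E:dom}, and define
\[
 m_i=\min\left\{\frac{|h(z)-h(z')|}{r_i\exp\psi_{a_i}(\log|f_i'(z)|)}\ :\ z\in E_i,\ |z'-z|=r_i\right\}>0.
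\]
We claim that
\begin{equation}\label{E:m}
 m_{i+1}\le(1+C(K)\delta^3)\,m_i.
\end{equation}
Let $z_0,z_1$ attain the minimum $m_i$, and let $x_0=\log|f_i'(z_0)|$. Let $T$ be a term that attains the maximum in $\psi_{a_i}(x_0)$, and let $\tilde T\le T$ be the corresponding term in $\psi_{a_{i+1}}$. On $Y$ put
\[
 W=\exp\bigl(\tilde T(x_0+\log|1+v'|)-\tilde T(x_0)\bigr).
\]
According to the choice of $T$, this weight is $1$, $|1+v'|$, or $W_\vartheta$ with $\vartheta=1/2+x_0/(2R)\in[0,1]$. By \eqref{E:linear}, Lemma~\ref{L:long} and the definition of $a_i$, every rectifiable curve $\gamma\subset Y$ joining $B(z_0/r,1)$ to $B(z_1/r,1)$ satisfies
\begin{equation}\label{E:lower}
 e^{\tilde T(x_0)}\int_\gamma W\,ds\ge e^{T(x_0)}(D-3V).
\end{equation}

For $z\in E_{i+1}\cap B(z_0,C_0r_i)$, the chain rule shows that $\log|f_{i+1}'(z)|$ is within $\delta^3$ of $x_0+\log|1+v'(z/r)|$. If $T$ is the third term, both numbers lie in $[-R,R]$. In all cases $\tilde T$ has slope between $0$ and $1$ in the relevant range, so
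\[
 \exp\psi_{a_{i+1}}(\log|f_{i+1}'(z)|)\ge e^{\tilde T(x_0)-\delta^3}W(z/r).
\]
Therefore the map
\[
 u\mapsto\frac{h(ru)}{r\,m_{i+1}e^{\tilde T(x_0)-\delta^3}}
\]
satisfies the second hypothesis of Lemma~\ref{L:short}, with the points $z_0/r,z_1/r$ and with $t=r_{i+1}/r$. The first hypothesis holds because $t\le\delta^5$ and, by Cauchy's estimate, $|v''|\le2\eps/\delta$ on $Y$. Combining that lemma with \eqref{E:lower}, we obtain
\[
 e^{T(x_0)}(D-3V-C_0)\le(1+C_0\delta^3)\,e^{\delta^3}\,\frac{|h(z_0)-h(z_1)|}{r\,m_{i+1}}.
\]
Since $|h(z_0)-h(z_1)|=m_i\,rD\,e^{T(x_0)}$, the claim \eqref{E:m} follows from \eqref{E:D}.

As $k\delta^3\le R\delta^{1/5}$, we get $m_k\le2m_0$ for small $\delta$. On the other hand, $\exp\psi_{a_k}(\log|f'|)=\max\{1,|f'|\}$, so \eqref{E:dom} gives $m_k\ge1/2$. Hence $m_0\ge1/4$, and
\[
 |h(r_0)-h(0)|\ge r_0e^{R/4-1}/4\ge M.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

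\subsection{Proof of (A)}
We use the notation of Section~\ref{S:fol}. Take $0<\eps<1$ with $(1+\eps)^{3(n-1)}\le K_0$, and take $\theta$ as in Proposition~\ref{P:flex}. For each integer $K$, Propositions~\ref{P:rigid} and~\ref{P:flex} provide a \emph{pattern}. It consists of a number $\tau(K)$, a segment $[p_-,p_+]$, a set $\Pi$, marked leaves, and a map $G$.

Choose integers $K_i\to\infty$, repeating each value so often that $\tau_i=\tau(K_i)$ satisfies $\sum\tau_i=\infty$. At stage $i$ we use the pattern for $K_i$.

We construct smooth diffeomorphisms $F_i$ of $\R^n$ and finite families $\mathcal I_i$ of segments in $\R^{n-1}$. For $I\in\mathcal I_i$, let $S_I$ be a similarity that preserves $\R^{n-1}$ and takes $[p_-,p_+]$ to $I$. Put $\Pi_I=S_I(\Pi)$. Let $u_I$ be the unit direction of $I$, and let $M_I$ be the value of $DF_i$ at an endpoint of $I$. We require:
\begin{enumerate}
\item[(i)] The sets $\Pi_I$ are disjoint and contain no endpoint of a segment in $\mathcal I_i$. For $i\ge1$, each lies in one of the corresponding sets of stage $i-1$.
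\item[(ii)] On the convex hull of $\Pi_I\cup I$, the ratio of the largest to the smallest singular value of $DF_i$ is less than $1+\eps$, and $\|DF_i-M_I\|\le\tau_i|M_Iu_I|/20$.
\end{enumerate}

Start with $F_0=\mathrm{id}$ and a single segment. Given stage $i$, put
\[
 F_{i+1}=F_i\circ S_I\circ G\circ S_I^{-1}\quad\text{on each }\Pi_I,
\]
and $F_{i+1}=F_i$ elsewhere. The images of the marked leaves under the maps $S_I$ are finitely many disjoint smooth arcs in the interiors of the sets $\Pi_I$. By (ii) and Proposition~\ref{P:flex}(c), the singular value ratio of $DF_{i+1}$ is less than $1+\eps$ on these arcs, and hence near them.

Let $\mathcal I_{i+1}$ consist of the images of all $\delta$-chords of the marked leaves. For small $\delta$, condition (ii) holds by continuity. Condition (i) holds because the arcs are nearly straight at small scales, while each pattern has its set $\Pi$ strictly between the hyperplanes perpendicular to $[p_-,p_+]$ at its endpoints. We also take $\delta$ small enough for Proposition~\ref{P:rigid}.

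The singular value ratio of $DF_i$ never exceeds $(1+\eps)^3$. So all the maps $F_i$ are $K_0$-quasiconformal. They equal the identity outside a closed ball $B_0$, which we take to contain all the segments. A subsequence converges to a $K_0$-quasiconformal map $F$. By (i), $F=F_i$ at the endpoints of the segments in $\mathcal I_i$.

Let $\Phi$ be any quasiconformal map of $\R^{n-1}$. For a segment $I=[p,p']$ put
\[
 \varrho(I)=\frac{|\Phi(p)-\Phi(p')|}{|F(p)-F(p')|}.
\]
We show that $\varrho$ is unbounded on $\bigcup_i\mathcal I_i$. Let $i$ be so large that $\Phi$ is $K_i$-quasiconformal, and let $I\in\mathcal I_i$. Use $S_I$ as coordinates. By (ii),
\[
 |F(p_+)-F(p_-)|\ge(1-\tau_i/20)\,|M_Ie|\,|p_+-p_-|.
\]
By (ii) and Proposition~\ref{P:flex}(b), the curve $F_i\circ G\circ c$ has speed at most $(1+\tau_i/5)|M_Ie|$ for each marked leaf $c$. So every $\delta$-chord $[p,p']$ of $c$ satisfies
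\[
 |F(p)-F(p')|\le(1+\tau_i/5)\,|M_Ie|\,\delta.
\]
Proposition~\ref{P:rigid} now gives a segment $I'\in\mathcal I_{i+1}$ with
\[
 \varrho(I')\ge\frac{(1+\tau_i)(1-\tau_i/20)}{1+\tau_i/5}\,\varrho(I)\ge(1+\tau_i/2)\,\varrho(I).
\]
Since $\sum\tau_i=\infty$, the function $\varrho$ is unbounded. Thus
\begin{equation}\label{E:notLip}
 \Phi\circ F^{-1}\text{ is not Lipschitz on }F(\R^{n-1}\cap B_0).
\end{equation}

Let $T$ be a M\"obius transformation that takes $\R^{n-1}\cup\{\infty\}$ to $\Sph^{n-1}$ and has its pole outside $B_0$. Then $\tilde F=T\circ F\circ T^{-1}$ is a $K_0$-quasiconformal map of $\R^n$. Let $\Omega$ be the image of the unit ball under $\tilde F$.

Suppose that $\varphi\colon\partial\Omega\to\Sph^{n-1}$ is a Lipschitz quasisymmetric homeomorphism. Let $\pi$ be the stereographic projection of $\Sph^{n-1}$ that sends $\varphi(T(\infty))$ to $\infty$. Then $\Phi=\pi\circ\varphi\circ T\circ F$ is a quasiconformal map of $\R^{n-1}$, and $\pi\circ\varphi\circ T$ is Lipschitz on $F(\R^{n-1}\cap B_0)$. This contradicts \eqref{E:notLip}.

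Finally, suppose that a quasiconformal map $u$ of $\Omega$ onto the unit ball has bounded derivative. Since $\Omega$ is quasiconvex, $u$ is Lipschitz. Since $u\circ\tilde F$ extends by reflection, the boundary values of $u$ form a quasisymmetric homeomorphism. We have just seen that this is impossible. \qed

\subsection{Proof of (B)}
Let $(S,d_\Delta)$ be a dyadic model sphere. As $\Delta(Q)$ is at least the side length of $Q$, the identity map from $(S,d_\Delta)$ to $S$ with its Euclidean metric is Lipschitz. It is a homeomorphism because $\Delta\to0$ uniformly.

Let $p$ be the center of a dyadic cube $Q$. Consider a chain joining $p$ to a point outside $\operatorname{int}Q$. If one of its cubes contains $Q$, the chain has sum at least $\Delta(Q)$. Otherwise, the subcubes of $Q$ in the chain have side lengths that add up to at least half the side length of $Q$, and the sum is at least $\Delta(Q)/2$. In the metric $d_\Delta$ we therefore have
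\begin{equation}\label{E:fat}
 B(p,\Delta(Q)/2)\subset\operatorname{int}Q,\qquad Q\subset\overline B(p,\Delta(Q)).
\end{equation}

Suppose that $g\colon(S,d_\Delta)\to\partial\Omega$ is a bi-Lipschitz homeomorphism. Then $u=\tilde F^{-1}\circ g$ is a quasisymmetric map of $(S,d_\Delta)$ onto $\Sph^{n-1}$. By \eqref{E:fat}, $u(\operatorname{int}Q)$ contains a ball of radius comparable to $\diam u(Q)$. Lemma~\ref{L:dyadic} shows that $u$ is also quasisymmetric for the Euclidean metric on $S$. So $g^{-1}=u^{-1}\circ\tilde F^{-1}$ is a Lipschitz quasisymmetric map of $\partial\Omega$ onto the Euclidean cube surface $S$. Since $S$ is bi-Lipschitz equivalent to $\Sph^{n-1}$, this contradicts (A). \qed

\subsection{Proof of (C)}
The disks $D_j=B(2^{-j},2^{-j-2})$, $j\ge1$, are disjoint and lie in the unit disk. On $D_j$ let $f$ be a rescaled copy of the map from Proposition~\ref{P:block} with $K=j$ and $M=4^j$. Let $f$ be the identity elsewhere. Then $f$ is a uniform limit of $K_0$-quasiconformal maps, so it is $K_0$-quasiconformal.

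We claim that no quasiconformal map $h$ of the plane satisfies
\begin{equation}\label{E:final}
 |h(z)-h(z')|\ge c\,\bigl(|z-z'|+|f(z)-f(z')|\bigr)
\end{equation}
for some $c>0$ and all $z,z'$. Indeed, Proposition~\ref{P:block} would give $\diam h(D_j)\ge c\,2^{j-2}$ for all large $j$, although $h$ is bounded on the unit disk.

Suppose that $J_h\ge1+J_f$ almost everywhere. Integrating over $B=B(z,|z-z'|)$ gives $|h(B)|\ge|B|+|f(B)|$. By quasisymmetry, these three areas are comparable to the squares of the three distances in \eqref{E:final}. So \eqref{E:final} holds, a contradiction. Since $h$ may be multiplied by a constant, $1+J_f$ is not comparable to any quasiconformal Jacobian.

The map $z\mapsto(z,f(z))$ is quasisymmetric. Following it by a bi-Lipschitz homeomorphism of the graph onto $\R^2$ would give a quasiconformal map that satisfies \eqref{E:final}. Likewise, if $f=g_1\circ g_2^{-1}$ with $g_1,g_2$ Lipschitz and quasiconformal, then $h=g_2^{-1}$ would satisfy \eqref{E:final}. Both are therefore impossible. \qed

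\begin{thebibliography}{BHS04}

\bibitem[Bis02]{Bi1} C.~J. Bishop, \emph{Quasiconformal Lipschitz maps, Sullivan's convex hull theorem and Brennan's conjecture}, Ark. Mat. \textbf{40} (2002), 1--26.

\bibitem[Bis07]{Bi2} C.~J. Bishop, \emph{An $A_1$ weight not comparable with any quasiconformal Jacobian}, Contemp. Math. \textbf{432} (2007), 7--18.

\bibitem[Bis11]{Bi3} C.~J. Bishop, \emph{A set containing rectifiable arcs QC-locally but not QC-globally}, Pure Appl. Math. Q. \textbf{7} (2011), 121--138.

\bibitem[BHS04]{BHS} M.~Bonk, J.~Heinonen, and E.~Saksman, \emph{The quasiconformal Jacobian problem}, Contemp. Math. \textbf{355} (2004), 77--96.

\bibitem[BK98]{BK} D.~Burago and B.~Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998), 273--282.

\bibitem[DS90]{DS} G.~David and S.~Semmes, \emph{Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings}, Analysis and partial differential equations, Dekker, New York, 1990, pp.~101--111.

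\bibitem[Hei01]{He} J.~Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, New York, 2001.

\bibitem[HM12]{HM} D.~A. Herron and D.~Meyer, \emph{Quasicircles and bounded turning circles modulo bi-Lipschitz maps}, Rev. Mat. Iberoam. \textbf{28} (2012), 603--630.

\bibitem[HB]{HB} T.~R. Huang and Y.~K. Bian, \emph{Bi-Lipschitz distortion and finite metric criteria for chord-arc hypersurfaces}, arXiv:2612.27232.

\bibitem[Kov]{Ko} L.~V. Kovalev, \emph{Quasiconformal Jacobians cannot blow up on every null set}, arXiv:2612.42435.

\bibitem[KM05]{KM} L.~V. Kovalev and D.~Maldonado, \emph{Mappings with convex potentials and the quasiconformal Jacobian problem}, Illinois J. Math. \textbf{49} (2005), 1039--1060.

\bibitem[Kui55]{Ku} N.~H. Kuiper, \emph{On $C^1$-isometric imbeddings. I}, Indag. Math. \textbf{17} (1955), 545--556.

\bibitem[Laa02]{La} T.~J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bi-Lipschitz embeddable to $\mathbb R^N$}, Bull. London Math. Soc. \textbf{34} (2002), 667--676.

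\bibitem[MS79]{MS} O.~Martio and J.~Sarvas, \emph{Injectivity theorems in plane and space}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{4} (1979), 383--401.

\bibitem[Mey10]{Me} D.~Meyer, \emph{Snowballs are quasiballs}, Trans. Amer. Math. Soc. \textbf{362} (2010), 1247--1300.

\bibitem[Roh01]{Ro} S.~Rohde, \emph{Quasicircles modulo bilipschitz maps}, Rev. Mat. Iberoamericana \textbf{17} (2001), 643--659.

\bibitem[V\"ai71]{Va} J.~V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math., vol.~229, Springer, Berlin, 1971.

\end{thebibliography}
\end{document}
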